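\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Intersection homology and nodal quintic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a quintic threefold in $\PP^4_{\C}$ whose only singularities are nodes has at most $130$ of them. Van Straten's example of 1993 is therefore optimal; the previous upper bound, due to Varchenko, was $135$. The proof treats the discriminant curve of a family of plane sections as the singular locus of a stratification of $\PP^2$, and studies intersection homology with coefficients in the monodromy of the family. Our main tool is a sharp quadratic inequality for the first intersection Betti number of any irreducible local system on the complement of a plane curve. It forces a quintic with more than $130$ nodes to contain a plane, and we then bound the number of nodes of quintics which contain one.
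\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Fr}, Friedman, following Cappell and Shaneson \cite{CS}, studied a singular subspace of codimension two in a manifold through the intersection homology of the ambient manifold, with coefficients in a local system which exists only on the complement. These groups satisfy duality, and their size is controlled by the strata and their links. For example, he bounds the power to which a prime divides an intersection Alexander polynomial by a sum of contributions from the complement and from the strata. A complex plane curve $C\subset\PP^2$ is another singular subspace of real codimension two. We will see that in this setting the local data give a \emph{quadratic} bound, valid for all irreducible coefficient systems. This bound is precise enough to decide a classical problem of projective geometry.

The problem is to find the largest possible number of nodes on a quintic threefold. Here a \emph{node} is an ordinary double point, and a hypersurface is \emph{nodal} if it has no other singularities. We work over $\C$. For nodal cubics and quartics in $\PP^4$ the maxima are $10$ and $45$, attained by the Segre cubic and the Burkhardt quartic. For quintics, Varchenko's spectral bound \cite{Va} allows $135$ nodes. Schoen \cite{Sc} studied a quintic with $125$ nodes, Hirzebruch \cite{Hi} constructed one with $126$, and van Straten \cite{vS} found one with $130$. To our knowledge, neither end of the range from $130$ to $135$ has been improved since. We determine the maximum:

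\begin{theorem}[Theorem \ref{T: main}]
A nodal quintic hypersurface in $\PP^4$ has at most $130$ nodes, and this number is attained.
\end{theorem}

We now describe the contents of the sections.

Section \ref{S: pencils} collects some elementary facts about pencils of plane quartics, and Section \ref{S: IH} sets up notation and states the results on intersection homology that we quote.

In Section \ref{S: bound}, we prove the quadratic bound. Let $V$ be a local system of rank $v$ on $\PP^2-C$. Write $b_i=\dim IH^i(\PP^2;V)$ and $\chi=\sum(-1)^ib_i$. If $T_j$ is the monodromy around the component $C_j$ of $C$, the \emph{conductor} of $V$ is $c=\sum_j\rk(T_j-1)\deg C_j$.

\begin{theorem}[Theorem \ref{T: bound}]
If $V$ is irreducible and non-constant, then
\begin{equation*}
(v+b_1)(\chi+3c-3v)\leq c^2.
\end{equation*}
\end{theorem}

\noindent The numbers $v$, $c$, and $\chi$ can be computed from the strata and their links, whereas $b_1$ is global. No assumption is made on the singularities of $C$. The proof applies Bogomolov's inequality to a good filtration of the $\mc D$-module which is the universal extension defined by $IH^1$. The closest earlier result that we know is Mochizuki's Bogomolov--Gieseker inequality for stable filtered flat bundles \cite[Corollary 14.5.1]{Mo}. Our use of a connection to bound the gaps in a Harder--Narasimhan filtration is a standard device (see \cite[\S 3]{Si}). For elliptic Calabi--Yau threefolds, a quadratic inequality of a similar shape was derived from anomaly cancellation by Park and Taylor \cite{PT}.

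In Section \ref{S: no plane}, we project a quintic from a general line through one of its nodes. The fibers have genus five, and we take $V$ to be the local system of their first cohomology groups. Each further node lowers $\chi$, and a large number of nodes makes $b_1$ large. At $131$ nodes the inequality fails, unless the projection contracts a plane:

\begin{theorem}[Theorem \ref{T: no plane}]
A nodal quintic threefold with at least $131$ nodes contains a plane.
\end{theorem}

Finally, in Section \ref{S: plane}, we consider a quintic which contains a plane $P$. The hyperplanes through $P$ cut out a residual pencil of quartic surfaces.

\begin{proposition}[Proposition \ref{P: residual}]
If $n_4$ members of the residual pencil have four irreducible components and $n_3$ have three, then the quintic has at most $124+2n_4+n_3$ nodes.
\end{proposition}

\noindent The results of Section \ref{S: pencils} then leave only the case $(n_4,n_3)=(2,3)$ with $131$ nodes, which we exclude by counting planes. The division according to whether the threefold contains a plane, and the use of the reducible members of the residual pencil, have a precedent in Kaloghiros's work on the defect of quartic threefolds \cite{Ka}.

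\section{Pencils of plane quartics}\label{S: pencils}

Throughout the paper, $e(\cdot)$ denotes the topological Euler characteristic. In this section, $\{C_t\}_{t\in\PP^1}$ is a pencil of plane quartics with exactly $16$ distinct base points.

By B\'ezout's theorem, any two members meet transversally. So every member is smooth at every base point $p$, and $t\mapsto T_pC_t$ is a projective isomorphism from $\PP^1$ to the pencil of lines through $p$. Every component of a member passes through a base point, so all members are reduced. A line contained in a member passes through exactly four base points, and two lines contained in different members meet at a base point.

Let $M(C_t)$ be the sum of the Milnor numbers of the singular points of $C_t$. The following count is familiar from the theory of nets (cf.\ \cite{LY}).

\begin{lemma}\label{L: 27}
We have $\sum_tM(C_t)=27$. A member containing two lines has $M\geq5$, a union of four lines has $M\geq 6$, and a union of four concurrent lines has $M=9$.
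\end{lemma}
\begin{proof}
The blow-up of the base points has Euler characteristic $19$, and it maps to $\PP^1$ with fibers $C_t$. Since $e(C_t)=-4+M(C_t)$, we get $19=-8+\sum M(C_t)$.

A reduced curve germ with $r$ branches has Milnor number $2\delta-r+1\geq\delta$. So if $C_t$ is written as a union of curves, $M(C_t)$ is at least the sum of their pairwise intersection numbers. This gives the bounds $5$ and $6$. An ordinary quadruple point has Milnor number $9$.
\end{proof}

The next lemma slightly strengthens the known fact that there is no complex $4$-net of order four.

\begin{lemma}\label{L: net}
If three members of the pencil are unions of four lines, then no other member contains two lines.
\end{lemma}
\begin{proof}
Suppose that a fourth member contains two lines. The three given members arrange the base points into a Latin square of order four, and the two further lines give two disjoint transversals of this square. Up to relabeling, a Latin square of order four is the addition table of $\Z/4$ or of $\F_4$, and the first has no transversal. So we may identify the base points with $\F_4^2$ in such a way that the lines of the three members are the parallel classes on which $x$, $y$, and $x+y$ are constant.

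A transversal is the graph of a permutation $\theta$ of $\F_4$ such that $\theta+\mathrm{id}$ is also a permutation. Every permutation of $\F_4$ is $\F_2$-affine, so $\theta(x)=\omega x+\gamma$ with $\omega\in\F_4-\F_2$. Two such graphs are disjoint only if they have the same slope. Hence there are four distinct one-dimensional subspaces $D_1,\dots,D_4$ of $\F_4^2$ such that all cosets of $D_1,D_2,D_3$, and two cosets of $D_4$, are cut out by lines of the corresponding members.

Let $L$ be a line of the first member, and let $p\neq p'$ be its intersections with the two lines of the fourth. The correspondence $T_pC_t\mapsto T_{p'}C_t$ is a projectivity between two pencils of lines which fixes their common line $L$. It is therefore a perspectivity: the points $T_pC_t\cap T_{p'}C_t$, for $C_t\not\supset L$, all lie on one line $A$.

For a pair $\{i,j\}\subset\{2,3,4\}$, write $p'-p=w_i+w_j$ in $\F_4^2$, with $w_i\in D_i$ and $w_j\in D_j$. Put $q=p+w_i$ and $q'=p+w_j$. Then $p,p',q,q'$ are the vertices of a complete quadrangle in $\PP^2$. Its sides $L=pp'$ and $L_{ij}=qq'$ lie in the first member, $pq$ and $p'q'$ lie in the $i$th, and $pq'$ and $p'q$ lie in the $j$th. (The only cosets of $D_4$ that occur are those through $p$ and $p'$.) The diagonal points $pq\cap p'q'$ and $pq'\cap p'q$ lie on $A$, and so they span it. By the harmonic property of the complete quadrangle, the third diagonal point $L\cap L_{ij}$ is the harmonic conjugate of $L\cap A$ with respect to $p$ and $p'$. In particular, it does not depend on $\{i,j\}$.

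The three lines $L_{ij}$ are different from $L$. They are also different from one another: two of the pairs always share an index $i$, and the line $L_{ij}$ determines $w_i$, hence $w_j$, hence $j$. Thus the four lines of the first member are concurrent. The same argument applies to the second and third members. These three members then contribute $27$ to the sum in Lemma \ref{L: 27}, which is impossible since the fourth member is singular.
\end{proof}

\begin{corollary}\label{C: 23}
Suppose that $n_4$ members of the pencil are unions of four lines, that $n_3$ further members each contain two lines, and that $2n_4+n_3\geq7$. Then $(n_4,n_3)=(2,3)$, and all of the remaining members are smooth.
\end{corollary}
\begin{proof}
Lemma \ref{L: net} excludes $n_4\geq3$. By Lemma \ref{L: 27},
\begin{equation*}
27\geq6n_4+5n_3\geq 35-4n_4\geq27.
\end{equation*}
So equality holds throughout.
\end{proof}

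\section{Intersection homology: notation and quoted results}\label{S: IH}

Let $C\subset\PP^2$ be a non-empty reduced curve with components $C_j$, let $U=\PP^2-C$, and let $V$ be a local system of complex vector spaces on $U$. We write $\mc{IC}(V)$ for the Deligne sheaf of middle perversity \cite{GM}, normalized so that $\mc{IC}(V)|_U=V$. Thus $\mc{IC}(V)[2]$ is perverse. Its hypercohomology is $IH^*(\PP^2;V)$, and we define $v$, $b_i$, $\chi$, and $c$ as in the introduction. These numbers do not change if $C$ is enlarged, or if $V$ is replaced by its complex conjugate $\bar V$.

The restriction $IH^1(\PP^2;V)\to H^1(U;V)$ is injective, $IH^0(\PP^2;V)=H^0(U;V)$, and $IH^i(\PP^2;V)$ is dual to $IH^{4-i}(\PP^2;V^\vee)$. For a general line $\ell$, the map $\pi_1(U\cap\ell)\to\pi_1(U)$ is onto by Zariski's theorem, so $H^1(U;V)\to H^1(U\cap\ell;V)$ is injective as well. We will use three further results.

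\medskip\noindent
\emph{The index formula.} The characteristic cycle of $\mc{IC}(V)[2]$ has the form
\begin{equation}\label{E: CC}
v\,[T^*_{\PP^2}\PP^2]+\sum_jc_j[T^*_{C_j}\PP^2]+\sum_qm_q[T^*_q\PP^2],
\end{equation}
where $c_j=\rk(T_j-1)$ and $q$ runs over finitely many points of $C$. Let $d_j$ and $d_j^\vee$ be the degree and the class of $C_j$, with $d_j^\vee=0$ for a line. By Kashiwara's index theorem \cite[Chapter IX]{KS}, $\chi$ is the intersection number of \eqref{E: CC} with the zero section. On $\PP^2$ this reads
\begin{equation*}
\chi=3v+\sum_jc_j(d_j^\vee-2d_j)+\sum_qm_q.
\end{equation*}
Therefore
\begin{equation}\label{E: sigma}
\sigma:=\sum_jc_j(d_j+d_j^\vee)+\sum_qm_q=\chi+3c-3v.
\end{equation}

\medskip\noindent
\emph{The decomposition theorem} \cite{BBD}. Let $\pi:Y\to B$ be a surjective morphism of smooth projective varieties, smooth over the dense open set $U$. Then $R\pi_*\C$ is the direct sum of the complexes $\mc{IC}(R^i\pi_*\C|_U)[-i]$ and of shifted intersection complexes supported in $B-U$.

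\medskip\noindent
\emph{The Radon transform.} Brylinski \cite[\S 5]{Br} shows that the Radon transform is an equivalence between the categories of perverse sheaves on $\PP^2$ and on the dual plane, each taken modulo constant sheaves. We need the following consequence. If $W$ is an irreducible non-constant local system on a dense open subset of $\PP^2$, then the local system $\lambda\mapsto IH^1(\lambda;W)$, defined for general lines $\lambda$, has at most one non-constant composition factor.

\section{A quadratic bound for the first intersection Betti number}\label{S: bound}

\begin{theorem}\label{T: bound}
Let $V$ be an irreducible non-constant local system on the complement of a curve in $\PP^2$. Then
\begin{equation}\label{E: bound}
(v+b_1)(\chi+3c-3v)\leq c^2.
\end{equation}
\end{theorem}

We prepare for the proof with three lemmas. Put $r=v+b_1$. Note that $c>0$, since $\pi_1(U)$ is generated by meridians. We use algebraic $\mc D$-modules on $\PP^2$, for which \cite{HTT} is a reference.

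\begin{lemma}\label{L: extension}
There is a holonomic $\mc D$-module $\mc M$ with a submodule $\mc O^{b_1}$ such that:
\begin{enumerate}
\item $\mc M$ is torsion-free of generic rank $r$ as an $\mc O$-module,
\item away from the zero section, $\mc M$ has the characteristic cycle of $\mc{IC}(V^\vee)[2]$,
\item every proper $\mc D$-submodule of $\mc M$ is contained in $\mc O^{b_1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mc N$ be the simple regular holonomic module which corresponds to $\mc{IC}(V^\vee)[2]$ under the Riemann--Hilbert correspondence. Its $\mc O$-torsion is a proper $\mc D$-submodule, hence zero. By Verdier duality,
\begin{equation*}
\Ext^1(\mc N,\mc O)\cong\Hom(\mc{IC}(V^\vee)[2],\C[3])\cong\Hom(\C[1],\mc{IC}(V)[2])=IH^1(\PP^2;V).
\end{equation*}
Let
\begin{equation*}
0\to\mc O^{b_1}\to\mc M\to\mc N\to0
\end{equation*}
be the universal extension, for which the connecting map $\Hom(\mc O^{b_1},\mc O)\to\Ext^1(\mc N,\mc O)$ is an isomorphism. The first two properties are clear.

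Suppose that a proper submodule $\mc M'$ is not contained in $\mc O^{b_1}$. Then it maps onto $\mc N$, so $\mc M/\mc M'$ is a non-zero quotient of $\mc O^{b_1}$. Since $\mc O$ is a simple $\mc D$-module, we obtain a map $\mc M\to\mc O$ whose restriction to $\mc O^{b_1}$ is non-zero. This restriction lies in the kernel of the connecting map, a contradiction.
\end{proof}

The numbers $v$, $c$, and $\chi$, and hence $\sigma$, are the same for $V^\vee$ as for $V$. Fix a good filtration of $\mc M$ by coherent $\mc O$-submodules $F_k$, and put $\gr_k=F_k/F_{k-1}$.

\begin{lemma}\label{L: growth}
For large $k$, the sheaf $F_k$ has rank $r$, and
\begin{equation*}
\deg F_k=ck+O(1),\qquad 2\ch_2(F_k)=\sigma k^2+O(k).
\end{equation*}
Moreover, there is an effective divisor $A$ such that $F_{k+1}\subset F_k(A)$ for all large $k$.
\end{lemma}
\begin{proof}
The graded module $\bigoplus\gr_k$ defines a coherent sheaf $\mc G$ on $\Phi=\mathrm{Proj}\,\mathrm{Sym}\,T_{\PP^2}$. This is the variety of incident point-line pairs, and $\mc O_\Phi(1)$ is the restriction of $\mc O(1,1)$ from $\PP^2\times(\PP^2)^\vee$. The support of $\mc G$ is a curve, and its cycle $Z$ is the projectivization of the characteristic cycle. The conormal curve of $C_j$ has bidegree $(d_j,d_j^\vee)$, and that of a point has bidegree $(0,1)$. So $\mc O_\Phi(1)$ has degree $\sigma$ on $Z$, by \eqref{E: sigma}. If $p:\Phi\to\PP^2$ is the projection, then $p_*Z=\sum c_jC_j$ has degree $c$.

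For large $k$ we have $\gr_k=p_*\mc G(k)$, and the higher direct images vanish. So $\gr_k$ is a torsion sheaf whose first Chern class has degree $c$, and $\chi(\PP^2,\gr_k)=\sigma k+\text{const}$. Summing over $k$, we find that the rank of $F_k$ is eventually constant, hence equal to $r$, that $\deg F_k=ck+O(1)$, and that $\chi(\PP^2,F_k)=\sigma k^2/2+O(k)$. The formula for $\ch_2$ now follows from the Riemann--Roch theorem,
\begin{equation*}
\chi(\PP^2,F_k)=r+\tfrac32\deg F_k+\ch_2(F_k).
\end{equation*}

Lastly, $\mc G$ is supported over $C$, so it is annihilated by the ideal of some positive multiple $A$ of $C$. The same is then true of $\gr_k$ for all large $k$.
\end{proof}

\begin{lemma}\label{L: gaps}
For large $k$, consecutive slopes in the Harder--Narasimhan filtration of $F_k$ differ by less than $a=\deg A$.
\end{lemma}
\begin{proof}
Let $0=H_0\subset H_1\subset\dots\subset H_l=F_k$ be the filtration, with slopes $s_1>\dots>s_l$. The connection maps $F_k$ into $\Omega^1\otimes F_{k+1}\subset\Omega^1\otimes F_k(A)$. So it induces $\mc O$-linear maps
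\begin{equation*}
H_i\to\Omega^1\otimes(F_k/H_i)(A)\subset(F_k/H_i)(a-1)^{\oplus3},
\end{equation*}
where the inclusion comes from the Euler sequence. Suppose that $s_i-s_{i+1}\geq a$ for some $0<i<l$. The smallest slope of the source then exceeds the largest slope of the target, so the map is zero. Hence the generic fiber of $H_i$ is stable under the connection. The sections of $\mc M$ which lie generically in $H_i$ therefore form a proper $\mc D$-submodule. By Lemma \ref{L: extension}, $H_1\subset H_i\subset\mc O^{b_1}$, and so $s_1\leq0$. But $s_1\geq(\deg F_k)/r>0$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: bound}]
Keep the notation of the last proof. Let $r_i$ be the rank of $H_i/H_{i-1}$, and let $s=(\deg F_k)/r$. Then $|s_i-s|\leq ra$ by Lemma \ref{L: gaps}. Bogomolov's inequality \cite[Theorem 3.4.1]{HL} says that a slope-semistable torsion-free sheaf on $\PP^2$ of rank $r_i$ and slope $s_i$ has $2\ch_2\leq r_is_i^2$. Thus
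\begin{equation*}
2\ch_2(F_k)\leq\sum r_is_i^2=rs^2+\sum r_i(s_i-s)^2\leq\frac{(\deg F_k)^2}{r}+r^3a^2.
\end{equation*}
Divide by $k^2$ and let $k\to\infty$. Lemma \ref{L: growth} gives $r\sigma\leq c^2$, which is \eqref{E: bound}.
\end{proof}

\begin{corollary}\label{C: conjugate}
The inequality \eqref{E: bound} also holds for $V=V_1\oplus\bar V_1$, where $V_1$ is irreducible and non-constant.
\end{corollary}
\begin{proof}
Passing from $V_1$ to $V$ doubles each of $v$, $b_1$, $\chi$, and $c$.
\end{proof}

\begin{remark}
If $V$ has rank one and monodromy $\zeta\neq1$ around every component of $C$, then $b_1$ is the multiplicity of $\zeta$ as a root of the Alexander polynomial of $C$ (see \cite{Li}). The sextic with nine cusps has Alexander polynomial $(t^2-t+1)^3$. For a primitive sixth root $\zeta$, we get $v=1$, $b_1=3$, $c=6$, and $\chi=e(U)-9=-6$. Both sides of \eqref{E: bound} are then $36$, so the theorem is sharp.
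\end{remark}

\section{Quintics which contain no plane}\label{S: no plane}

From now on, $X\subset\PP^4$ is a nodal quintic with $\nu\geq1$ nodes. A smooth quintic threefold has Euler characteristic $-200$, so $e(X)=\nu-200$.

\subsection{Projection from a node}

Choose coordinates in which $p=(1:0:0:0:0)$ is a node. Then $X$ has an equation
\begin{equation*}
x_0^3f_2+x_0^2f_3+x_0f_4+f_5=0,
\end{equation*}
where $f_i$ is a form of degree $i$ on $\PP^3$ and the quadric $f_2=0$ is smooth. The lines of $X$ through $p$ correspond to the common zeros of the $f_i$. As $X$ is irreducible, some $f_i$ is not divisible by $f_2$. So this zero set has dimension at most one, and its one-dimensional components $Z_1,\dots,Z_k$ have total degree
\begin{equation}\label{E: h}
h=\sum\deg Z_i\leq10.
\end{equation}
We allow $k=h=0$.

Let $Y_0$ be the blow-up of $X$ at all of its nodes. Projection from $p$ gives a morphism $\varphi:Y_0\to\PP^3$ which is generically finite of degree three. The prime divisors that it contracts are the $\nu-1$ exceptional quadrics over the other nodes and the strict transforms of the $k$ cones over the $Z_i$. We will call these the \emph{contracted divisors}.

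Choose a general point $o\in\PP^3$, and let $Y$ be the blow-up of $Y_0$ at the three points of $\varphi^{-1}(o)$. Projection from $o$ gives a morphism
\begin{equation*}
\pi:Y\to\PP^2.
\end{equation*}
Its general fiber is the normalization of a plane quintic with one node, and so has genus five. Choose a curve $C\subset \PP^2$ such that $\pi$ is smooth over $U=\PP^2-C$, and put
\begin{equation*}
V=R^1\pi_*\C|_U.
\end{equation*}
This local system is self-dual, and $v=10$.

Nodes are rational singularities, so $h^{1,0}(Y)=h^{2,0}(Y)=0$ and $h^{3,0}(Y)=1$. In particular $\dim H^3(Y)\geq2$. Since $e(Y)=e(X)+3\nu+6=4\nu-194$, Poincar\'e duality gives
\begin{equation}\label{E: H2}
\dim H^2(Y)\geq2\nu-97.
\end{equation}

\subsection{The conductor and the monodromy}

Let $\ell\subset\PP^2$ be a general line. It corresponds to a plane $\Pi\subset\PP^3$ through $o$, and $(o,\Pi)$ is a general flag. By Bertini's theorem, $S_0=\varphi^{-1}(\Pi)$ is the minimal resolution of a quintic surface whose only singularity is a node at $p$. So $S_0$ has the Hodge numbers of a smooth quintic surface. The surface $S=\pi^{-1}(\ell)$ is the blow-up of $S_0$ at three points, and therefore
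\begin{equation}\label{E: S}
H^1(S)=0,\qquad h^{2,0}(S)=4,\qquad h^{1,1}(S)=48,\qquad e(S)=58.
\end{equation}
The map $S_0\to\Pi$ contracts exactly $h$ curves, one over each point of $\Pi\cap\bigcup Z_i$.

\begin{lemma}\label{L: fibers}
Each fiber of $S\to\ell$ has exactly one irreducible component which is not contracted by $\varphi$. Consequently, if $m_t$ is the number of components of the fiber over $t$, then $\sum_t(m_t-1)=h$.
\end{lemma}
\begin{proof}
Call a line $\lambda\subset\Pi$ \emph{split} if at least two components of its preimage in $S_0$ map onto it. Since $\varphi$ has degree three, one of these components is birational to $\lambda$ and so is a rational curve. As $h^{2,0}(S_0)>0$, the surface $S_0$ is not uniruled, and it contains at most countably many rational curves. The split lines form a constructible set, so there are only finitely many of them. None passes through the general point $o\in\Pi$. The fibers of $S\to\ell$ are the preimages of the lines through $o$, and each contracted curve lies in exactly one of them.
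\end{proof}

\begin{lemma}\label{L: conductor}
The conductor of $V$ is $c=74-h$.
\end{lemma}
\begin{proof}
We have $c=\sum_{t\in\ell}c_t$, where $c_t$ is the codimension of the invariants of the local monodromy at $t$. For a fibration of a smooth surface, $H^1$ of the fiber $S_t$ is isomorphic to this space of invariants. Hence
\begin{equation*}
e(S_t)=1-(10-c_t)+m_t=-8+c_t+(m_t-1).
\end{equation*}
By \eqref{E: S} and Lemma \ref{L: fibers}, $58=-16+c+h$.
\end{proof}

\begin{lemma}\label{L: irreducible}
Either $V$ is irreducible, or $V=V_1\oplus\bar V_1$ with $V_1$ irreducible of rank five.
\end{lemma}
\begin{proof}
Over a dense open subset of $\Pi$, the direct image of $\C$ under $S_0\to\Pi$ is $\C\oplus W$, where $W$ has rank two. The monodromy group of the triple cover is the symmetric group or $\Z/3$. Accordingly, $W$ is irreducible, or it is the sum of two conjugate non-constant systems of rank one. For a general line $\lambda\subset\Pi$,
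\begin{equation*}
H^1(\varphi^{-1}(\lambda))=IH^1(\lambda;W).
\end{equation*}
By Brylinski's theorem, each irreducible summand of $W$ contributes a summand of this local system on the dual plane with at most one non-constant composition factor. By Zariski's theorem, this remains true after restriction to the pencil of lines through the general point $o$. The restriction is $V|_\ell$. It is semisimple, and it has no invariants because $H^1(S)=0$ (see \cite[\S 4]{De}). So each of the one or two summands is irreducible. Finally, $V$ and $V|_\ell$ have the same monodromy group.
\end{proof}

\subsection{The intersection Betti numbers}

\begin{proposition}\label{P: betti}
The intersection Betti numbers of $V$ satisfy
\begin{equation*}
\nu-98-k\leq b_1\leq46-h,\qquad \chi\geq2-2b_1.
\end{equation*}
\end{proposition}
\begin{proof}
The decomposition theorem gives
\begin{equation}\label{E: decomposition}
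R\pi_*\C\cong\C\oplus\mc{IC}(V)[-1]\oplus\C[-2]\oplus\mc K,
\end{equation}
with $\mc K$ supported on $C$. Put $Y_U=\pi^{-1}(U)$ and $S_U=S\cap Y_U$. On restriction to $U$ or to $U\cap\ell$, the group $H^2(\PP^2)$ and the hypercohomology of $\mc K$ map to zero, while $IH^1(\PP^2;V)$ and $H^0(\PP^2)$ inject. So both of the maps
\begin{equation*}
H^2(Y)\to H^2(Y_U),\qquad H^2(Y)\to H^2(S_U)
\end{equation*}
have rank $b_1+1$.

The kernel of the first map is spanned by the classes of the prime divisors $D\subset\pi^{-1}(C)$. The three exceptional planes over $o$ dominate $\PP^2$, so they are not among these. Suppose that $D$ is not one of the contracted divisors. Then $\varphi(D)$ is the cone with vertex $o$ over a component $C_j$ of $C$. There is only one such $D$ for each $j$. Indeed, $\ell$ meets $C_j$ at general points, and two such divisors would give two uncontracted components in the fiber over such a point, contrary to Lemma \ref{L: fibers}. So all components of $\pi^*C_j$ other than $D$ are contracted divisors. It follows that the kernel is spanned by the class of $\pi^*\mc O(1)$ and the classes of the $\nu-1+k$ contracted divisors. By \eqref{E: H2},
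\begin{equation*}
b_1+1\geq(2\nu-97)-(\nu+k),
\end{equation*}
which is the lower bound.

The second map factors through $H^{1,1}(S)$, since $h^{2,0}(Y)=0$. The components of the fibers of $S\to\ell$ span a subspace of $H^{1,1}(S)$ which maps to zero in $H^2(S_U)$. By Zariski's lemma on the intersection form of a fiber and Lemma \ref{L: fibers}, this subspace has dimension $h+1$. So $b_1+1\leq48-(h+1)$, which is the upper bound.

The kernel of $H^3(Y)\to H^3(Y_U)$ consists of classes supported on a proper subvariety, so it has Hodge types $(2,1)$ and $(1,2)$ only \cite[8.2.8]{De}. As $h^{3,0}(Y)=1$, this map has rank at least two. By \eqref{E: decomposition}, its rank is at most $b_2$. Thus $b_2\geq2$. Lemma \ref{L: irreducible} gives $b_0=0$, and duality gives $b_4=0$ and $b_3=b_1$. Hence $\chi=b_2-2b_1\geq2-2b_1$.
\end{proof}

\begin{theorem}\label{T: no plane}
A nodal quintic threefold with at least $131$ nodes contains a plane.
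\end{theorem}
\begin{proof}
Suppose that $\nu\geq131$ and that $X$ contains no plane. Then no $Z_i$ is a line, so $k\leq h/2$. Put $r=10+b_1$. By \eqref{E: h}, Lemma \ref{L: conductor}, and Proposition \ref{P: betti}, we have $c=74-h\geq64$ and
\begin{equation}\label{E: range}
\frac c2+6=43-\frac h2\leq r\leq56-h=c-18.
\end{equation}
By Lemma \ref{L: irreducible}, either Theorem \ref{T: bound} or Corollary \ref{C: conjugate} applies to $V$. Since $\chi\geq22-2r$, we obtain $r(3c-8-2r)\leq c^2$. In other words,
\begin{equation*}
Q(r):=(c-r)(2r-c)-8r\leq0.
\end{equation*}
But $Q$ is a concave function of $r$, and at the two ends of the range \eqref{E: range} it takes the values
\begin{equation*}
Q\left(\frac c2+6\right)=2c-120>0,\qquad Q(c-18)=10c-504>0.
\end{equation*}
This is a contradiction.
\end{proof}

\section{Quintics which contain a plane}\label{S: plane}

\subsection{The residual pencil}

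Suppose that $X$ contains the plane $P=\{x_0=x_1=0\}$, so that it has an equation $x_0G_0+x_1G_1=0$ with quartics $G_0$ and $G_1$. The singular points of $X$ on $P$ are the common zeros of $G_0$ and $G_1$ on $P$. At such a point, the quadratic part of the equation is non-degenerate only if $G_0|_P$ and $G_1|_P$ have independent differentials. So $P$ contains exactly $16$ nodes, and these are the base points of the pencil of plane quartics
\begin{equation*}
C_t=\{t_0G_0+t_1G_1=0\}\cap P,\qquad t=(t_0:t_1)\in\PP^1.
\end{equation*}

The hyperplane $t_1x_0=t_0x_1$ meets $X$ in the union of $P$ and the quartic surface $R_t$ defined in that hyperplane by $t_0G_0+t_1G_1=0$. Since $R_t\cap P=C_t$ is a reduced curve, $R_t$ is reduced and does not contain $P$. Let $m_t$ now denote the number of irreducible components of $R_t$. If $m_t=4$, then $R_t$ consists of four planes. If $m_t=3$, it consists of two planes and an irreducible quadric. Let $n_4$ and $n_3$ be the numbers of members of these two kinds.

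\begin{proposition}\label{P: residual}
With this notation, $\nu\leq124+2n_4+n_3$.
\end{proposition}
\begin{proof}
Let $X'$ be the strict transform of $X$ in the blow-up of $\PP^4$ along $P$. It maps to $\PP^1$ with fibers $R_t$. The map $X'\to X$ is a small resolution of the $16$ nodes on $P$, and it is an isomorphism elsewhere. So $e(X')=\nu-184$, and the general $R_t$ is a smooth K3 surface. Let $\nu_t$ be the number of nodes of $X'$ on $R_t$, and put $\epsilon_t=e(R_t)+\nu_t-24$. Then
\begin{equation}\label{E: excess}
\sum_t\epsilon_t=(e(X')-48)+(\nu-16)=2\nu-248.
\end{equation}

Blow up the nodes of $X'$ to obtain a smooth projective threefold with a map $g$ to $\PP^1$. The fiber $\hat R_t$ of $g$ has $m_t+\nu_t$ components, and $e(\hat R_t)=e(R_t)+3\nu_t$. Let $H$ be the local system of rank $22$ formed by $H^2$ of the smooth fibers. Let $T_t$ be its local monodromy at $t$, and put $\gamma_t=\rk(T_t-1)$. By the decomposition theorem,
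\begin{equation*}
Rg_*\C\cong\C\oplus\mc{IC}(H)[-2]\oplus\C[-4]\oplus\bigoplus_{t,i}K^i_t[-i],
\end{equation*}
where $K_t^i$ is a vector space supported at $t$ and the stalk of $\mc{IC}(H)$ at $t$ is the space of invariants of $T_t$. By duality, $\dim K_t^i=\dim K_t^{6-i}$. The fibers are surfaces, so $K^i_t=0$ for $i>4$, and $\dim K_t^4=m_t+\nu_t-1$. Thus
\begin{equation*}
e(\hat R_t)=24-\gamma_t+2(m_t+\nu_t-1)-\dim K_t^3,
\end{equation*}
and so
\begin{equation}\label{E: local}
\epsilon_t\leq2(m_t-1)-\gamma_t.
\end{equation}

We claim that $\gamma_t\geq2$ if $R_t$ is reducible. Suppose instead that $\gamma_t\leq1$. Since $T_t$ preserves a non-degenerate symmetric form, it is the identity or a reflection. So the limit Hodge structure at $t$ is pure with $h^{2,0}=1$, and $T_t$ is an automorphism of it. The $(-1)$-eigenspace is a Hodge substructure of rank at most one, hence of type $(1,1)$. So the invariant part has $h^{2,0}=1$. By the local invariant cycle theorem, the invariant part is a quotient of the mixed Hodge structure $H^2(\hat R_t)$ (see \cite[Chapter 11]{PS}). Now $\gr^W_2H^2(\hat R_t)$ embeds in $H^2$ of the disjoint union of resolutions of the components of $\hat R_t$ \cite[8.2.5]{De}. Hence some component has positive geometric genus. But every component is birational to a surface of degree at most three in $\PP^3$. This proves the claim.

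By \eqref{E: local}, we now have $\epsilon_t\leq0$ if $m_t\leq2$, $\epsilon_t\leq2$ if $m_t=3$, and $\epsilon_t\leq4$ if $m_t=4$. So \eqref{E: excess} gives $2\nu-248\leq4n_4+2n_3$.
\end{proof}

\begin{corollary}\label{C: type}
Suppose that $\nu\geq131$. Then $\nu=131$, and every plane $P\subset X$ has $(n_4,n_3)=(2,3)$ and meets exactly $14$ other planes of $X$ in a line.
\end{corollary}
\begin{proof}
By Theorem \ref{T: no plane}, $X$ contains a plane. For any such plane $P$, Proposition \ref{P: residual} gives $2n_4+n_3\geq7$. Distinct planes in $R_t$ cut out distinct lines in $C_t$, since $C_t$ is reduced. So Corollary \ref{C: 23} shows that $(n_4,n_3)=(2,3)$, and then $\nu\leq131$. It also shows that the remaining curves $C_t$ are smooth, so the remaining surfaces $R_t$ are irreducible. The planes of $X$ which meet $P$ in a line are precisely the planes contained in the $R_t$, and there are $2\cdot4+3\cdot2=14$ of them.
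\end{proof}

\subsection{Counting the planes}

\begin{theorem}\label{T: main}
A nodal quintic hypersurface in $\PP^4$ has at most $130$ nodes, and this number is attained.
\end{theorem}
\begin{proof}
A nodal quintic with $130$ nodes is constructed in \cite{vS}. Suppose that $\nu\geq131$, so that Corollary \ref{C: type} applies. Each plane of $X$ is spanned by the nodes on it, so the number $m\geq1$ of planes is finite. Each plane lies in exactly two hyperplanes which meet $X$ in five planes. Thus $5$ divides $2m$, and so $5$ divides $m$.

The planes of $X$ through a node $p$ give lines on the projectivized tangent cone, which is a smooth quadric surface. They therefore fall into two families, according to the ruling. Two planes of the same family meet only at $p$, and two planes of opposite families meet in a line. For a plane $P\subset X$ and a node $p\in P$, let $\alpha(P,p)$ be the number of planes through $p$ in the family of $P$, including $P$ itself. Let $\beta(P,p)$ be the number in the opposite family. In the sums below, $p$ runs over nodes.

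Each of the $14$ planes which meet $P$ in a line contains four of the nodes on $P$. Each of the remaining $m-15$ planes meets $P$ in a single point. That point is a node, because the Zariski tangent space of $X$ there has dimension four. Hence
\begin{equation}\label{E: sums}
\sum_{p\in P}\beta(P,p)=56,\qquad\sum_{p\in P}\alpha(P,p)=16+(m-15)=m+1.
\end{equation}
If the two families at $p$ have sizes $a_p$ and $a'_p$, then the sum of $\alpha(P,p)-\beta(P,p)$ over the planes through $p$ is $(a_p-a_p')^2$. So \eqref{E: sums} gives
\begin{equation}\label{E: squares}
\sum_p(a_p-a'_p)^2=m(m-55).
\end{equation}
It follows that $m=55$ or $m\geq60$. On the other hand, counting the nodes which lie on at least one plane gives
\begin{equation}\label{E: count}
131\geq\sum_P\sum_{p\in P}\frac1{\alpha(P,p)+\beta(P,p)}.
\end{equation}

Suppose first that $m\geq60$. By \eqref{E: sums} and the Cauchy--Schwarz inequality, each inner sum in \eqref{E: count} is at least $16^2/(m+57)$. Thus
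\begin{equation*}
131\geq\frac{256\,m}{m+57}\geq\frac{256\cdot60}{117}>131,
\end{equation*}
which is absurd.

So $m=55$. By \eqref{E: squares}, $\alpha(P,p)=\beta(P,p)$ for all $P$ and $p$. Fix $P$. Every $C_t$ is smooth at the base points, so a node $p\in P$ lies on exactly one component of each $R_t$. Therefore $\beta(P,p)=2+j_p$, where $j_p\in\{0,1,2,3\}$ is the number of members $R_t$ with three components in which $p$ lies on one of the two planes. Each of these three members gives a pair of lines in $P$. Each pair contains eight nodes, and two different pairs have exactly four nodes in common. Hence
\begin{equation*}
\sum_{p\in P}j_p=24,\qquad\sum_{p\in P}j_p(j_p-1)=24.
\end{equation*}
As there are $16$ nodes on $P$, we get $\sum(j_p-1)=8$ and $\sum(j_p-1)(j_p-2)=8$. For $j\in\{0,1,2,3\}$,
\begin{equation*}
\frac1{2+j}\geq\frac13-\frac{j-1}{12}+\frac{(j-1)(j-2)}{60},
\end{equation*}
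with equality unless $j=0$. Therefore
\begin{equation*}
\sum_{p\in P}\frac1{2\beta(P,p)}\geq\frac12\left(\frac{16}3-\frac8{12}+\frac8{60}\right)=\frac{12}5.
\end{equation*}
Now \eqref{E: count} gives $131\geq55\cdot\frac{12}5=132$. This contradiction completes the proof.
\end{proof}

\begin{remark}
The argument does not classify the quintics with exactly $130$ nodes. In particular, we do not claim that van Straten's quintic is the only one.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{Br} J.-L. Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986), 3--134.

\bibitem{CS} S.~Cappell and J.~Shaneson, \emph{Singular spaces, characteristic classes, and intersection homology}, Ann. of Math. \textbf{134} (1991), 325--374.

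\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57, and \textbf{44} (1974), 5--77.

\bibitem{Fr} G.~Friedman, \emph{Intersection Alexander polynomials}, Topology \textbf{43} (2004), 71--117.

\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{Intersection homology II}, Invent. Math. \textbf{72} (1983), 77--129.

\bibitem{Hi} F.~Hirzebruch, \emph{Some examples of threefolds with trivial canonical bundle}, Gesammelte Abhandlungen II, Springer, 1987, 757--770.

\bibitem{HTT} R.~Hotta, K.~Takeuchi, and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second ed., Cambridge University Press, 2010.

\bibitem{Ka} A.-S. Kaloghiros, \emph{The defect of Fano 3-folds}, J. Algebraic Geom. \textbf{20} (2011), 127--149.

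\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Li} A.~Libgober, \emph{Alexander polynomial of plane algebraic curves and cyclic multiple planes}, Duke Math. J. \textbf{49} (1982), 833--851.

\bibitem{LY} A.~Libgober and S.~Yuzvinsky, \emph{Cohomology of the Orlik--Solomon algebras and local systems}, Compositio Math. \textbf{121} (2000), 337--361.

\bibitem{Mo} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011); numbering as in arXiv:0803.1344.

\bibitem{PT} D.~S. Park and W.~Taylor, \emph{Constraints on 6D supergravity theories with abelian gauge symmetry}, J. High Energy Phys. (2012), no.~1, 141.

\bibitem{PS} C.~Peters and J.~Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.

\bibitem{Sc} C.~Schoen, \emph{On the geometry of a special determinantal hypersurface associated to the Mumford--Horrocks vector bundle}, J. Reine Angew. Math. \textbf{364} (1986), 85--111.

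\bibitem{Si} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994), 47--129.

\bibitem{vS} D.~van Straten, \emph{A quintic hypersurface in $\PP^4$ with 130 nodes}, Topology \textbf{32} (1993), 857--864.

\bibitem{Va} A.~N. Varchenko, \emph{On the semicontinuity of the spectrum and an upper bound for the number of singular points of a projective hypersurface}, Soviet Math. Dokl. \textbf{27} (1983), 735--739.

\end{thebibliography}

\end{document}
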